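\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{closingtheorem}{Closing Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newcommand{\D}{\mathcal D}

\begin{document}

\title[Sinks or hyperbolicity beyond the $C^1$ topology]{Sinks or hyperbolicity for dissipative\\ surface diffeomorphisms beyond the $C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ma\~n\'e's dichotomy between hyperbolicity and infinitely many sinks for dissipative surface diffeomorphisms in the $C^r$ topology, for an explicit $r>1$ which depends only on bounds for the first derivative. The main step is a closing lemma at critical points, based on finite time stable manifolds.
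\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Hyperbolicity and sinks}

A basic problem of smooth dynamics is to decide which kinds of chaotic behaviour survive all small perturbations. Uniformly hyperbolic attractors do. Strange attractors of H\'enon type are expected not to: arbitrarily close to a map with such an attractor there should be one with a \emph{sink}, that is, a periodic orbit whose eigenvalues all have modulus less than one. More generally, for area contracting diffeomorphisms of surfaces one expects that
\begin{center}
\emph{a failure of hyperbolicity can always be perturbed into a sink.}
\end{center}
This is known for perturbations which are small in the $C^1$ topology. Such perturbations give no control of distortion, on which the finer theory of these maps depends. In this paper we prove it for perturbations which are small in $C^r$, for some $r>1$.

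\subsection{Historical remarks}

Newhouse \cite{New74} found open sets of $C^2$ surface diffeomorphisms in which the generic map has infinitely many sinks. In the converse direction, Ma\~n\'e \cite{Man82} proved that a $C^1$ generic surface diffeomorphism either satisfies Axiom A or has infinitely many sinks or sources. He later proved the $C^1$ stability conjecture \cite{Man88}. Pujals and Sambarino \cite{PujSam00} showed that hyperbolicity and homoclinic tangencies are together $C^1$ dense. These results rest on the closing lemma of Pugh \cite{Pug67} and the perturbation lemma of Franks \cite{Fra71}, whose proofs use the invariance of the $C^1$ norm under rescaling and do not apply for any $r>1$.

In higher regularity, density of hyperbolicity is known in dimension one \cite{KozSheStr07}, and a closing lemma is known for Hamiltonian surface diffeomorphisms \cite{AsaIri16}. In the dissipative case, Ures \cite{Ure95} approximated the attractors of Benedicks and Carleson \cite{BenCar91} by homoclinic tangencies, and hence by sinks, using their exponential estimates. Crovisier and Pujals \cite{CroPuj18} showed that for disc diffeomorphisms whose stable manifolds separate the disc, the support of every invariant measure lies in the closure of the periodic points. Their argument makes no perturbation and does not create sinks. To our knowledge Ma\~n\'e's dichotomy has been open for every $r>1$, even for strongly dissipative maps.

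\subsection{Finite time stable manifolds and critical points}

A small $C^r$ perturbation supported in a disc of radius $R$ moves points by much less than $R^r$. To close an orbit we therefore need a disc which the rest of the orbit avoids, and which is larger \emph{by a power} than the gap to be closed. Taking closest returns gains only a constant factor.

We gain the power at \emph{critical points}. Roughly speaking, these are points at which the direction most expanded by the recent past is contracted in the future. An orbit can be shifted in this direction as it passes such a point, and the shift then dies out along a finite time stable manifold. We use this freedom to steer the orbit into an empty disc, and we close it there.

Finite time stable manifolds go back to \cite{BenCar91}. Holland and Luzzatto \cite{HolLuz06} showed that their convergence needs only summability conditions, the first of which concerns the ratios $H_k$ between the smaller and the larger singular value of $Df^k$. We use their comparison of successive most contracted directions, but only along the times at which a normalized derivative sets a record. This requires no assumption on Lyapunov exponents.

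Critical points as the obstruction to a dominated splitting are due to Pujals and Rodriguez Hertz \cite{PujRod07}, see also \cite{CroPuj26}; ours are a finite time variant. The selection of shortest returns to thin rectangles comes from \cite{Pug67,Man82}, and the use of a small rotation to produce a sink comes from \cite{Man82}.

\subsection{Main Results}

Let $M$ be a closed Riemannian surface, $U\subset M$ a nonempty open set, $L\geq 2$ and $1/L\leq b<1$. We put
\[
\lambda=\frac{\log(1/b)}{\log L},\qquad \alpha=\Big(\frac{\lambda}{200}\Big)^2,\qquad r=1+\alpha .
\]
We work in the closure of the $C^\infty$ diffeomorphisms in the $C^r$ topology, which is a Baire space containing all $C^2$ diffeomorphisms. Let $\D$ be the open subset of those $f$ for which $f(\overline U)\subset U$ and
\[
\|Df_x\|<L,\qquad \|(Df_x)^{-1}\|<L,\qquad |\det Df_x|<b\qquad\text{for all }x\in\overline U .
\]
Every $C^2$ diffeomorphism which contracts area on the closure of a trapping region belongs to such a set. We write $\Omega(f)$ for the set of nonwandering points of $f$ in $U$. It is compact and contained in $\bigcap_{j\geq 0}f^j(U)$. Only sinks in $U$ are counted.

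\begin{maintheorem}
Let $f\in\D$ be a $C^2$ diffeomorphism with finitely many sinks. Then either $\Omega(f)$ is uniformly hyperbolic, or there are diffeomorphisms arbitrarily $C^r$ close to $f$ which have more sinks than $f$.
\end{maintheorem}

\begin{corollary}[Ma\~n\'e's dichotomy]\label{c:mane}
If $f\in\D$ is not a $C^r$ limit of maps $g$ with $\Omega(g)$ hyperbolic, then every map in a residual subset of some $C^r$ neighbourhood of $f$ has infinitely many sinks.
\end{corollary}

\begin{corollary}[Stability]\label{c:stab}
Let $f\in\D$ be $C^2$ with finitely many sinks. If $g|\Omega(g)$ is topologically conjugate to $f|\Omega(f)$ for all $g$ which are $C^r$ close to $f$, then $\Omega(f)$ is hyperbolic.
\end{corollary}

\begin{corollary}[Density of sinks]\label{c:disc}
If $\overline U$ is a smooth closed disc, then the maps which have a sink are open and dense in $\D$.
\end{corollary}

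\begin{corollary}[Closing]\label{c:closing}
Let $f\in\D$ be $C^2$ and let $x\in U$ belong to a minimal set. Then there are diffeomorphisms arbitrarily $C^r$ close to $f$ with a periodic point arbitrarily close to $x$.
\end{corollary}

Corollary \ref{c:disc} applies, for example, near any dissipative H\'enon map with a trapping disc. The exponent $\alpha$ is small and tends to zero in the conservative limit, and the method does not reach $r=2$. We do not create homoclinic tangencies, and we do not know how to remove the finiteness assumption from Corollary \ref{c:stab}.

All these statements follow from one perturbation result. Recall that a compact invariant set has a \emph{dominated splitting} if it carries two continuous invariant line fields $E,F$ with $\|Df^n|E\|\leq\frac12\|Df^n|F\|$ at every point, for some $n\geq1$.

\begin{closingtheorem}
Let $f\in\D$ be $C^2$ and let $X\subset\Omega(f)$ be a nonempty compact invariant set which contains no sink and has no dominated splitting. For every $\varepsilon>0$ there are a finite orbit segment of $f$ ending within $\varepsilon$ of $X$, and a $C^2$ diffeomorphism $g$ which is $\varepsilon$-close to $f$ in the $C^r$ topology, such that $g$ has a sink passing within $\varepsilon$ of the segment. If $X$ is minimal, the segment can be taken in $X$.
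\end{closingtheorem}

In Section \ref{s:app} we deduce the other results from the Closing Theorem. In Section \ref{s:finite} we define critical points and construct the finite time stable manifolds. In \ref{s:geom} we select the orbit segment to be closed; this is where the empty disc is found. We close the segment in \ref{s:close}, estimate the perturbation in \ref{s:smooth}, and turn the periodic orbit into a sink in \ref{s:contr}.

\section{Dominated sets and applications}\label{s:app}

The dominated case is covered by Theorem B of \cite{PujSam00}.

\begin{theorem*}[Pujals--Sambarino]
Let $f$ be a $C^2$ diffeomorphism of a closed surface and $X$ a compact invariant set of nonwandering points with a dominated splitting. Suppose that all periodic points in $X$ are hyperbolic saddles. Then $X$ is the union of a hyperbolic set and finitely many normally hyperbolic periodic circles, on each of which the return map is conjugate to an irrational rotation.
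\end{theorem*}

The Lyapunov exponent along such a circle is zero. In $U$ the circle is therefore normally attracting, and it is $C^2$ by \cite{HirPugShu77}. An arbitrarily $C^2$ small perturbation makes its return map Morse--Smale, and so creates a sink on it.

\begin{proof}[Proof of the Main Theorem]
Let $X$ be $\Omega(f)$ with the sinks removed. This set is compact, and we may assume that it is nonempty. The sinks of $f$ persist under small perturbations. A non-hyperbolic periodic orbit in $X$ has one eigenvalue $\pm1$ and one of modulus less than one, so it can be perturbed into a new sink. Suppose then that all periodic points in $X$ are saddles. If $X$ has a dominated splitting, then either $\Omega(f)$ is hyperbolic or there is a circle as above.

Otherwise choose a neighbourhood $W$ of the sinks with $f(W)\subset W$ and $\overline W\cap X=\emptyset$. For small $\varepsilon$ the segment given by the Closing Theorem avoids $W$. The sink which passes near it is therefore not the continuation of a sink of $f$.
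\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mane}]
Let $\mathcal V\subset\D$ be an open neighbourhood of $f$ in which $\Omega(g)$ is never hyperbolic, and let $\mathcal V_k$ be the open set of maps in $\mathcal V$ with at least $k$ sinks. Smooth maps are dense in $\mathcal V_k$, and by the Main Theorem each of them lies in the closure of $\mathcal V_{k+1}$. So every $\mathcal V_k$ is dense in $\mathcal V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:stab}]
By the Kupka--Smale theorem and the conjugacies, every $g$ near $f$ has only countably many periodic points in $U$. They are all hyperbolic, since otherwise making $g$ linear near the orbit would produce an arc of periodic points. Sinks can therefore be continued along any path of maps near $f$, and their number is locally constant. Now apply the Main Theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:disc}]
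By the Main Theorem it suffices to show that a smooth $f$ with $\Omega(f)$ hyperbolic has a sink. Extend $f|\overline U$ to the sphere, adding a single source to the nonwandering set. A surface diffeomorphism with hyperbolic nonwandering set satisfies Axiom A \cite{NewPal73}, so the extension has an attracting basic set. If this set is not a sink, it disconnects the sphere \cite{Ply74}. The complementary components which do not contain the source then form a nonempty invariant open subset of $U$. This contradicts the contraction of area.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:closing}]
We may assume that the minimal set $X$ is not periodic. If $X$ has a dominated splitting, it is a union of circles as above, or it is hyperbolic and Anosov's closing lemma applies. If not, the Closing Theorem applies. In each case we find maps $g\to f$ with periodic points tending to $X$. By minimality their orbits accumulate on every point of $X$.
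\end{proof}

\section{Finite time local stable manifolds}\label{s:finite}

From now on $f$ and $X$ are as in the Closing Theorem.

\subsection{Notation}

The construction depends on a large integer $N$, which we take divisible by $24$. Constants $C$ and $O(\cdot)$ may depend on $f$ and $\D$, but never on $N$ or on the orbit considered. We use the scales
\[
K=L^{2N},\qquad \theta=L^{-10N},\qquad \ell=L^{-25N/\lambda},\qquad \delta=b^{N/400}.
\]
Since $\lambda\leq1$, we have $\ell\leq L^{-25N}$ and $L^{-N}\leq\delta^{400}$.

For $j\in\mathbb Z$ let $x_j=f^j(x)$, $J_j=J_j(x)=|\det Df^j_x|$ and
\[
B^j_x=J_j^{-2/5}Df^j_x .
\]
This is a cocycle, and for $x\in U$ and $j\geq0$,
\begin{equation}\label{e:B}
\|B^1_x\|\leq L^2,\qquad \|(B^1_x)^{-1}\|\leq L,\qquad |\det B^j_x|=J_j^{1/5}\leq b^{j/5}.
\end{equation}
We often use the identity $\|P^{-1}\|=\|P\|/|\det P|$ for $2\times2$ matrices. In particular the ratio of the singular values of $Df^j_x$ is $H_j=J_j^{1/5}/\|B^j_x\|^2$. When $H_j<1$ we write $e^{(j)}$ for a most contracted unit vector.

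Near a given orbit we work in the exponential charts at its points. There $f$ has the form $u\mapsto Df_{x_j}u+O(|u|^2)$, with derivative $Df_{x_j}+O(|u|)$, and lengths are distorted by a factor $1+O(|u|)$. Along orbits in $U$ the second derivatives of $f^{\pm j}$ are $O(L^{2j})$.

\subsection{Distortion}

\begin{lemma}\label{l:dist}
Let $x\in f(U)$ and suppose that $\|B^j_x\|\leq L^2K$ for $0\leq j\leq n$. Then for all $y$ with $d(x,y)\leq\theta$ and all $0\leq j\leq n$,
\[
Df^j_y=Df^j_x\big(I+O(K^{-2})\big).
\]
\end{lemma}

\begin{proof}
Write $Df^j_y=Df^j_xS_j$. As long as $\|S_j\|\leq2$ on the whole disc, we have $|y_j-x_j|\leq2\theta\|Df^j_x\|$. Hence $S_{j+1}=(I+\Delta_j)S_j$ with
\[
\|\Delta_j\|\leq C\theta\,\|(Df^{j+1}_x)^{-1}\|\,\|Df^j_x\|^2\leq C\theta\,\|Df^j_x\|^3/J_j\leq C\theta K^3J_j^{1/5}.
\]
The sum of these bounds is $O(\theta K^3)=O(K^{-2})$, and the lemma follows by induction.
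\end{proof}

\subsection{Critical points}

Let $\tau(x)\leq\infty$ be the first $j\geq0$ with $\|B^j_x\|>K$. By \eqref{e:B} we have $\tau(x)>N$, and $\|B^j_x\|\leq L^2K$ for $0\leq j\leq\tau(x)$.

\begin{definition*}
A point $c\in f^N(U)$ is \emph{critical} if $\tau(c)<\infty$ and there is a unit vector $v\in T_cM$ such that
\[
|B^j_cv|\leq1\qquad\text{for all }-N\leq j\leq\tau(c).
\]
\end{definition*}

We call $t\geq 0$ a \emph{record time} of $x$ if $\|B^t_x\|\geq\|B^j_x\|$ for all $0\leq j\leq t$.

\begin{lemma}\label{l:record}
Let $t\geq N$ be a record time of $x\in U$, and let $t'\leq\infty$ be the next one. If $x_t$ is not critical, then $t'-t\leq\tau(x_t)$. In particular $\|B^{j-t}_{x_t}\|\leq L^2K$ for $t\leq j\leq t'$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector along the image of the direction most expanded by $B^t_x$. For $0\leq j<t'$ we have $|B^{j-t}_{x_t}v|\leq\|B^j_x\|/\|B^t_x\|\leq1$. If $\tau(x_t)<t'-t$, this says that $x_t$ is critical.
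\end{proof}

\begin{lemma}\label{l:exist}
The set $X$ contains a critical point.
\end{lemma}

\begin{proof}
Suppose that $\tau(x)=\infty$ for some $x\in X$. By Lemma \ref{l:dist}, $\|Df^j\|\to0$ uniformly on the disc of radius $\theta$ about $x$. Since $x$ is nonwandering, some large iterate maps this disc into itself as a contraction. The orbit of $x$ then converges to a sink, which must lie in $X$, a contradiction. So $\tau$ is finite on $X$, and by compactness it is bounded there by some $T$.

If $X$ contains no critical point, Lemma \ref{l:record} shows that the record times of each $x\in X$, starting from $\tau(x)$, have gaps at most $T$. Thus $\|B^j_x\|\geq L^{-T}$ and $H_j\leq L^{2T}b^{j/5}$ for all $j\geq0$. Uniform exponential decay of $H_j$ on a compact invariant set is equivalent to the existence of a dominated splitting \cite[Theorem A]{BocGou09}, which $X$ does not have.
\end{proof}

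The next lemma disposes of critical points which return quickly.

\begin{lemma}\label{l:short}
Let $c\in f^{2N}(U)$ be critical, and suppose that $d(c,c_p)\leq L^{-6N}$ for some $1\leq p\leq N/2$. Then $f$ has a sink passing within $L^{-3N}$ of $c$.
\end{lemma}

\begin{proof}
Let $\Phi$ be $f^{2p}$ in the chart at $c$, and put $P=D\Phi(0)$ and $J=\det P$. Then $|\Phi(0)|\leq L^{-5N}$, and $J>0$ because $\Phi$ is the square of $f^p$ in this chart. The matrix $P^{-1}$ differs from $D(\Phi^{-1})(0)$ by $O(L^{-3N})$. Criticality at the times $\pm2p$ thus gives, as $N\to\infty$,
\[
|Pv|\leq(1+o(1))J^{2/5},\qquad |P^{-1}v|\leq(1+o(1))J^{-2/5}.
\]
Since $P+JP^{-1}=(\operatorname{tr}P)I$ and $J\leq(1+o(1))b^2$, we get
\[
|\operatorname{tr}P|\leq(1+o(1))(J^{2/5}+J^{3/5})\leq J^{1/5}+J^{4/5}.
\]
So the spectral radius of $P$ is at most $J^{1/5}$. Putting $P$ in triangular form over $\mathbb C$ and rescaling one coordinate, we obtain a norm with $|u|\leq|u|'\leq CL^N|u|$ and $\|P\|'\leq b^{1/5}$. On the ball $|u|'\leq L^{-7N/2}$ we have $\|D\Phi-P\|'\leq CL^{-N/2}$, and $|\Phi(0)|'\leq CL^{-4N}$. Hence $\Phi$ maps this ball into itself as a contraction.
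\end{proof}

\subsection{Pointwise convergence}\label{s:point}

Let $c\in f^{2N}(U)$ be critical with vector $v$, and let $d(x,c)\leq\theta$. We use the chart at $c$ to regard $v$ as a vector at nearby points. Let $t_0$ be the first time at which $\|B^{t_0}_x\|\geq K/2$. It is a record time of $x$, and by \eqref{e:B} and Lemma \ref{l:dist},
\begin{equation}\label{e:t0}
N\leq t_0\leq\tau(c),\qquad |B^j_xv|\leq2\quad\text{for }0\leq j\leq t_0 .
\end{equation}
We call $m\geq0$ \emph{admissible} if there is no record time $t$ of $x$ with $t_0\leq t<m$ and $x_t$ critical. Put
\[
G_j=\max\big\{K,\ \max_{0\leq i\leq j}\|B^i_x\|\big\}.
\]

\begin{lemma}\label{l:point}
If $m$ is admissible, there is a unit vector $w=v+O(K^{-1})$ such that
\[
|B^j_xw|\leq CK/G_j\qquad\text{for }0\leq j\leq m.
\]
If moreover $m\geq t_0$ is a record time, then $w=\pm e^{(m)}$.
\end{lemma}

\begin{proof}
If $m<t_0$, take $w$ along $v$. Otherwise let $w$ be the most contracted unit vector at the last record time not exceeding $m$. For consecutive record times $t_0\leq t<t'\leq m$, Lemma \ref{l:record} gives
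\[
\sin\angle(e^{(t)},e^{(t')})\leq\frac{|B^{t'}_xe^{(t)}|}{\|B^{t'}_x\|}\leq CKH_t=\frac{CKJ_t^{1/5}}{\|B^t_x\|^2}.
\]
Summing over the later record times, we find $\angle(e^{(t)},w)\leq CK/\|B^t_x\|^2$, where angles are taken between lines. Now let $t_0\leq j\leq m$, and let $t$ be the last record time not exceeding $j$. By Lemma \ref{l:record} again,
\[
|B^j_xw|\leq|B^j_xe^{(t)}|+\|B^j_x\|\,\angle(e^{(t)},w)\leq CK/\|B^t_x\|\leq CK/G_j .
\]
In particular $B^{t_0}_x$,  which has norm at least $K/2$, is bounded on both $v$ and $w$. So $w=v+O(K^{-1})$ after a choice of sign. The estimate for $j<t_0$ now follows from \eqref{e:t0}.
\end{proof}

\subsection{The stable curve}

We next pass from the vector $w$ to true orbits. The size of the curve obtained is independent of $m$.

\begin{lemma}\label{l:curve}
Let $m$ be admissible and $|s|\leq2\ell$. There is a point $x'=x+sw+O(\ell^2)$ such that
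\[
d(f^j(x'),x_j)\leq C\ell\, b^{2j/5}\qquad\text{for }0\leq j\leq m,
\]
and such that $P_1=Df^m_{x'}$ satisfies
\begin{equation}\label{e:P1}
|P_1v|\leq CK^{-1}\|P_1\|+Cb^{2m/5}.
\end{equation}
If $m\geq t_0$ is a record time, the last term in \eqref{e:P1} can be omitted.
\end{lemma}

\begin{proof}
The vectors $w_j=Df^j_xw$ and $z_j=Df^j_xw^\perp$ span a parallelogram of area $J_j$, and
\[
|w_j|\leq CKJ_j^{2/5}/G_j,\qquad |z_j|\leq J_j^{2/5}G_j .
\]
In the charts along the orbit of $x$ we must solve $u_{j+1}=Df_{x_j}u_j+\epsilon_j(u_j)$, where $\epsilon_j(u)=O(|u|^2)$. Write $u_j=p_jw_j+q_jz_j$ and consider the compact convex set of sequences with
\[
|p_j|\leq2|s|,\qquad |q_j|\leq|s|K/G_j^2\qquad(0\leq j\leq m).
\]
On this set $|u_j|\leq C|s|KJ_j^{2/5}/G_j\leq C|s|J_j^{2/5}$, so that
\begin{equation}\label{e:eps}
|\epsilon_j(u_j)|\leq C\ell J_j^{2/5}|u_j|.
\end{equation}
By Cramer's rule, $\epsilon_j(u_j)=\hat p_jw_{j+1}+\hat q_jz_{j+1}$ with
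\[
|\hat p_j|\leq C|s|\ell KJ_j^{1/5},\qquad |\hat q_j|\leq C|s|\ell K^2J_j^{1/5}/G_j^2 .
\]
Since $G_j$ is nondecreasing and $\ell K$ is small, the continuous map
\[
(p_j,q_j)_j\longmapsto\Big(s+\sum_{i<j}\hat p_i,\ -\sum_{j\leq i<m}\hat q_i\Big)_j
\]
sends the set into itself. A fixed point, which exists by Brouwer's theorem, is an orbit with $p_0=s$, $q_0=O(|s|\ell)$ and $q_m=0$. This defines $x'$.

The derivative along the orbit of $x'$ obeys a linear recursion of the same form, for which \eqref{e:eps} also holds. The same argument with $s=1$ therefore gives a vector $w'=w+O(\ell)$ with $|P_1w'|\leq C|w_m|$. This proves \eqref{e:P1}. Finally $|\det P_1|$ is comparable to $J_m$, because the distances between the two orbits are summable. If $m\geq t_0$ is a record time, it follows that
\[
\frac{|P_1w'|}{\|P_1\|}\leq\frac{C|P_1w'|^2}{|\det P_1|}\leq\frac{C|w_m|^2}{J_m}=CH_m\leq CK^{-2},
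\]
which gives the last assertion.
\end{proof}

\section{The periodic attractor}

We now prove the Closing Theorem. We need two more scales,
\[
\rho=\delta^3\ell,\qquad \eta=\delta^4\ell .
\]
We shall close a gap of size $O(\eta)$ inside an empty disc of radius $\rho$.

\subsection{Geometry}\label{s:geom}

Let $j_0=\lceil21N/\lambda\rceil$ and $U_*=f^{j_0+1}(U)$. This is a forward invariant neighbourhood of $\Omega(f)$. Contraction of area forces it to have holes.

\begin{lemma}\label{l:holes}
The points within $\ell$ of $U_*$ belong to $f^{j_0}(U)$. Every disc of radius $\theta/10$ contains a point at distance greater than $\ell$ from $U_*$.
\end{lemma}

\begin{proof}
A path from $U_*$ to the boundary of $f^{j_0}(U)$ pulls back to a path from $f(U)$ to $\partial U$. Its length is therefore at least $L^{-j_0}/C>\ell$. The area of $f^{j_0}(U)$ is at most $Cb^{j_0}\leq CL^{-21N}$, which is much smaller than $\theta^2$.
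\end{proof}

By Lemma \ref{l:exist} there is a critical point in $X$. It is nonwandering, so there is an orbit segment in $U_*$, of positive length, whose two endpoints lie within $\eta/4$ of it. If $X$ is minimal we take this segment in $X$. This is the segment in the statement of the Closing Theorem. We shorten it twice.

\medskip
\noindent\emph{First selection.} Choose a shortest subsegment $\Sigma$ of positive length whose two endpoints lie within $\eta/4$ of a common critical point, and call that point $c$. By minimality,
\begin{equation}\label{e:isol}
\begin{gathered}
\text{a critical point of $\Sigma$ which is not an endpoint is at distance}\\
\text{greater than $\eta/4$ from all other points of $\Sigma$.}
\end{gathered}
\end{equation}
If Lemma \ref{l:short} applies to $c$, the Closing Theorem holds with $g=f$. So we assume that
\begin{equation}\label{e:noshort}
d(c,c_p)>L^{-6N}\qquad\text{for }1\leq p\leq N/2 .
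\end{equation}

\medskip
\noindent\emph{Second selection.} Let $v$ be the vector attached to $c$, and let $(\xi,\zeta)$ be the coordinates along $v$ and $v^\perp$ in the chart at $c$. By Lemma \ref{l:holes} there are points $o^\pm=(\xi^\pm,\zeta^\pm)$ within $\theta/10$ of $(0,\pm\theta/2)$ and at distance greater than $\ell$ from $\Sigma$. The polygonal line through $o^-$, $0$, $o^+$ is the graph $\xi=\gamma(\zeta)$ of a $1$-Lipschitz function. Define a corridor and a family of thin rectangles by
\[
Z=\{\zeta^-\leq\zeta\leq\zeta^+,\ |\xi-\gamma(\zeta)|\leq3\delta\ell\},\qquad
T(y)=y+[-\ell,\ell]\times[-\eta,\eta].
\]
Among the subsegments of $\Sigma$ of positive length whose last point $y$ lies in $Z$ and whose first point lies in $T(y)$, choose a shortest one, and call it $x_0,\dots,x_n$. There is such a subsegment, because $\Sigma$ itself qualifies. Both $x_0$ and $x_n$ are within $\theta$ of $c$, so $n>N/2$ by \eqref{e:noshort}. By minimality,
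\begin{equation}\label{e:tile}
x_j\notin T(x_n)\qquad\text{for }0<j<n .
\end{equation}
Replacing $v$ by $-v$ if necessary, we may assume that $\xi\leq\gamma(\zeta)$ at $x_n$.

Minimality says nothing about the visits of the segment just outside $Z$, which may be very dense. The purpose of the holes is to ensure that, by moving from $x_n$ in the direction $v$, we get well inside $Z$.

\begin{lemma}\label{l:empty}
For all $\sigma\in[\delta\ell,2\delta\ell]$ outside a set of length $O(\delta^2\ell)$, the disc of radius $2\rho$ about $x_n+\sigma v$ contains none of the points $x_1,\dots,x_{n-1}$.
\end{lemma}

\begin{proof}
All these discs lie in
\[
\Pi=x_n+[\delta\ell-2\rho,\,2\delta\ell+2\rho]\times[-2\rho,2\rho].
\]
As $x_n\in Z$ is at distance greater than $\ell$ from $o^\pm$, its second coordinate is more than $2\rho$ from $\zeta^\pm$. Moreover $|\xi-\gamma(\zeta)|\leq2\delta\ell+4\rho$ on $\Pi$. Hence $\Pi\subset Z$.

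If $x_i,x_j\in\Pi$, with $0<i<j<n$, had second coordinates within $\eta$ of each other, we would have $x_j\in Z$ and $x_i\in T(x_j)$, against minimality. So $\Pi$ contains at most $4\rho/\eta+1=O(\delta^{-1})$ of the points. Each of them excludes an interval of values of $\sigma$ of length at most $4\rho$.
\end{proof}

\subsection{Closing the orbit}\label{s:close}

The shift by $\sigma v$ will be produced by a small displacement at an earlier time. Let $k\geq1$ be the first integer with $\|B^{-k}_c\|\geq\delta^{-5}$. Since $\|B^{-j}_c\|\geq b^{-j/10}$, we have $k\leq N/8$, and hence $n-k>N/3$. Put $A=Df^k_{c_{-k}}$. Then $L^{-N}\leq\|A\|\leq\|B^{-k}_c\|\leq L\delta^{-5}$. For every vector $u$, criticality gives
\begin{equation}\label{e:A}
|\langle Au,v^\perp\rangle|\leq|\det A|\,|A^{-1}v|\,|u|=\frac{|B^{-k}_cv|}{\|B^{-k}_c\|}\,\|A\|\,|u|\leq\delta^5\|A\|\,|u| .
\end{equation}
On the disc of radius $2L^N\theta$ about $c_{-k}$ we have
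\begin{equation}\label{e:A2}
Df^k=A+O(L^{-6N}\|A\|).
\end{equation}
Let $R=\ell/(4\|A\|)$, so that $\delta^5\ell/C\leq R\leq L^N\ell$. By \eqref{e:A} and \eqref{e:A2}, $f^k$ maps the disc of radius $2R$ about $x_{n-k}$ into $T(x_n)$. So \eqref{e:tile} gives
\begin{equation}\label{e:kick}
d(x_j,x_{n-k})>2R\qquad\text{for }0\leq j<n-k .
\end{equation}
Let $a$ be a unit vector most expanded by $A$, with sign chosen so that $Aa=\|A\|(v+O(\delta^5))$.

We apply \ref{s:point} to $x=x_0$. Let $m$ be the first record time $t\geq t_0$ at which $x_t$ is critical, if there is one with $t<n-k$, and let $m=n-k$ otherwise. In both cases $m$ is admissible and $m>N/3$.

Given $\sigma\in[\delta\ell,2\delta\ell]$, choose $s$ so that $x_0+sv$ and $x_n+\sigma v$ have the same first coordinate. Then $|s|\leq2\ell$, and Lemma \ref{l:curve} provides a point $x'$. Put $x''=x_{n-k}+\sigma a/\|A\|$ and
\[
y_j=\begin{cases}
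f^j(x') & \text{if }0\leq j\leq m,\\
x_j & \text{if }m<j\leq n-k,\\
f^{j-n+k}(x'') & \text{if }n-k<j\leq n .
\end{cases}
\]
The points $y_1,\dots,y_n$ will form the periodic orbit. By construction,
\begin{equation}\label{e:ends}
y_0=x_n+\sigma v+O(\eta),\qquad y_n=x_n+\sigma v+O(\eta),
\end{equation}
and, since $b^{2N/15}\leq\delta^{53}$,
\begin{equation}\label{e:middle}
d(y_j,x_j)\leq\delta^{50}\ell\qquad\text{for }N/3\leq j\leq n-k .
\end{equation}
Consider the discs
\[
D_1=D(x_m,\delta^6\ell),\qquad D_2=D(x_{n-k},R),\qquad D_3=D(y_n,\rho),
\]
taken in the charts at $x_m$, $c_{-k}$ and $c$ respectively. The disc $D_1$ is used only if $m<n-k$.

\begin{lemma}\label{l:free}
One can choose $\sigma$ so that these discs are pairwise disjoint and each contains exactly one of the points $y_1,\dots,y_n$, namely $y_m$, $y_{n-k}$ and $y_n$ respectively.
\end{lemma}

\begin{proof}
Take $\sigma$ as in Lemma \ref{l:empty}. Call an index $j$ \emph{middle} if $N/3\leq j\leq n-k$, and \emph{outer} otherwise.

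For middle indices the assertion about $y_j$ follows from \eqref{e:middle}, combined with \eqref{e:isol} for $D_1$, with \eqref{e:kick} for $D_2$, and with Lemma \ref{l:empty} for $D_3$. The last two facts, applied to $x_m$, also show that $D_1$ is disjoint from the much larger discs $D_2$ and $D_3$.

By \eqref{e:noshort}, the points $c_{-k},\dots,c_{N/3}$ are at mutual distance at least $L^{-7N}$. For an outer index, $y_j$ is within $L^{-8N}$ of $c_j$ if $j<N/3$, and of $c_{j-n}$ if $j>n-k$. The discs $D_2$ and $D_3$ lie within $L^{-8N}$ of $c_{-k}$ and $c$. So they are disjoint, and the only point with outer index which they contain is $y_n\in D_3$.

It remains to keep the points with outer index out of $D_1$. For each such index Taylor's formula gives
\[
y_j=x_j+(\sigma+\sigma_j)a_j+O(L^{4N}\ell^2),
\]
where $\sigma_j$ and the vector $a_j$ do not depend on $\sigma$, and $|\sigma+\sigma_j|\leq2\ell$. The error term is smaller than $\delta^6\ell$. If $y_j\in D_1$ for some $\sigma$, then \eqref{e:isol} forces $|a_j|\geq\delta^4/C$. The values of $\sigma$ for which this happens therefore lie in an interval of length $O(\delta^2\ell)$. There are at most $N$ outer indices. Altogether we have excluded a set of length $O(N\delta^2\ell)$ from an interval of length $\delta\ell$, and $N\delta\to0$.
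\end{proof}

\subsection{Smoothness}\label{s:smooth}

We fix such a $\sigma$ and put $g=f\circ h$, where $h$ is supported in the discs of Lemma \ref{l:free} and satisfies
\[
h(y_m)=x_m\quad(\text{if }m<n-k),\qquad h(y_{n-k})=x'',\qquad h(y_n)=y_0 .
\]
Then $y_1,\dots,y_n$ is a periodic orbit of $g$.

To construct $h$, consider one of the discs, with centre $o$ and radius $R'$, and let $y\mapsto y'$ be the move prescribed in it. By \eqref{e:ends}, \eqref{e:middle} and the definition of $x''$, both $y$ and $y'$ are within $C\delta R'$ of $o$. Let $\chi$ be a fixed smooth function, supported in the unit disc and equal to $1$ near the origin. Let $\mathcal R_\psi$ be the rotation by an angle $|\psi|\leq\delta$, to be chosen below. We set
\[
h(u)=u+\chi\Big(\frac{u-o}{R'}\Big)\big(y'+\mathcal R_\psi(u-y)-u\big).
\]
Then $h(y)=y'$ and $Dh_y=\mathcal R_\psi$, while $\|h-\mathrm{id}\|_{C^1}\leq C\delta$ and $\|D^2h\|\leq C\delta/R'$. In particular $h$ is a diffeomorphism. All three radii are at least $\ell^2$, so by interpolation and the choice of $\alpha$,
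\[
\|h-\mathrm{id}\|_{C^r}\leq C\delta\,\ell^{-2\alpha}=C\delta\,L^{\lambda N/800}=C\delta^{1/2}.
\]
Since $f$ is $C^2$, the map $g$ is $C^2$ and tends to $f$ in the $C^r$ topology as $N\to\infty$, whatever the angles.

\subsection{Contraction}\label{s:contr}

We finally choose the angles $\psi_i$ in the discs $D_i$. For any two $2\times2$ matrices $P',P''$, one of the angles $\psi=0$ and $\psi=\delta$ satisfies
\begin{equation}\label{e:rot}
\|P''\mathcal R_\psi P'\|\geq\tfrac14\delta\,\|P''\|\,\|P'\| .
\end{equation}
Indeed, for one of them the rotated image of the direction most expanded by $P'$ makes an angle of at least $\delta/2$ with the direction most contracted by $P''$.

Let $P_1=Df^m_{y_0}$. If $m=n-k$, put $Q=P_1$. If $m<n-k$, put $Q=Df^{n-k-m}_{x_m}\mathcal R_{\psi_1}P_1$, with $\psi_1$ chosen by \eqref{e:rot}. In the first case $b^{2m/5}\leq\delta^{50}$, and in the second the last term of \eqref{e:P1} is absent. In both cases, therefore,
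\[
|Qv|\leq C\delta^{50}(\|Q\|+1).
\]
Now put $P=Df^k_{x''}\mathcal R_{\psi_2}Q$, with $\psi_2$ chosen by \eqref{e:rot}, so that $\|A\|\,\|Q\|\leq C\delta^{-1}\|P\|$. In the chart at $c$ the derivative of $g^n$ at $y_n$ is $P\mathcal R_{\psi_3}$. If $\|P\|<1$ we take $\psi_3=0$, and the orbit is a sink.

Suppose that $\|P\|\geq1$. The bound on $Qv$ and $\|A\|\leq L\delta^{-5}$ give $|Pv|\leq C\delta^{45}\|P\|$. By \eqref{e:A} and \eqref{e:A2}, $|\langle Pu,v^\perp\rangle|\leq C\delta^4\|P\|\,|u|$ for all $u$. In the basis $v,v^\perp$ this means that
\[
\frac{P}{\|P\|}=\begin{pmatrix}0&\pm1\\0&0\end{pmatrix}+O(\delta^4),
\qquad
\frac{\operatorname{tr}(P\mathcal R_\psi)}{\|P\|}=\pm\sin\psi+O(\delta^4).
\]
The trace thus vanishes for some $|\psi_3|\leq\delta$. For this angle both eigenvalues have modulus $|\det P|^{1/2}\leq Cb^{n/2}<1$, and the orbit is again a sink.

In either case the sink passes within $O(\ell)$ of the point $x_n$ of the original segment. Taking $N$ large completes the proof of the Closing Theorem. \qed

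\end{document}
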